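\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\D}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A sharp exit time inequality]{Arbitrary L\'evy operators: a sharp exit time inequality, maximum principles and boundary estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns the Dirichlet problem for an arbitrary L\'evy operator $L$ in an arbitrary set $D$. Our main result is that Spitzer's identity for half-spaces holds as an inequality for every Borel set. In particular, the torsion function of an open set $D$ is bounded pointwise by $\exp(-\log(-L)\Ind_D)$. As applications we obtain a lower bound for the principal eigenvalue, a sharp Phragm\'en--Lindel\"of principle, the Friedland--Hayman inequality for stable operators, and the optimal boundary decay for operators of order $2s$ under a Dini type condition. We complement the inequality by two-sided capacitary estimates with absolute constants.
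\end{abstract}

\maketitle

\section{\bf Introduction}

We study the general L\'evy operator
\begin{equation}\label{Opt}
Lu=\operatorname{trace}(aD^2u)+b\cdot\nabla u+\int_{\Rd}\bigl(u(x+y)-u(x)-\Ind_{\{|y|\le1\}}\,y\cdot\nabla u(x)\bigr)\,\nu(\D y),
\end{equation}
where $a$ is a non-negative definite matrix, $b\in\Rd$ and $\int(1\wedge|y|^2)\,\nu(\D y)<\infty$. Let $X$ be the L\'evy process generated by $L$ and $P_t$ its semigroup. We write $\Prob_x$ and $\Exp_x$ when $X_0=x$, and define the symbol $\Psi$ by $\Exp_0[e^{i\xi\cdot X_t}]=e^{-t\Psi(\xi)}$. Our general reference is \cite{Sato}. For a Borel set $D$ and $q\ge0$ put
\[
\tau=\tau_D=\inf\{t>0:X_t\notin D\},\qquad w_q(x)=\Exp_x\Bigl[\int_0^\tau e^{-qt}\,\D t\Bigr].
\]
For open $D$ this is the probabilistic solution of $qw-Lw=1$ in $D$ with zero exterior data, and $w_0$ is the torsion function.

Biswas and Modasiya \cite{BM} treat the mixed local-nonlocal case $a=I$, $b=0$, $\nu(\D y)=j(y)\D y$ under a sector condition on the symbol. They solve the Dirichlet problem in Lipschitz domains and derive an Alexandrov--Bakelman--Pucci (ABP) estimate, a narrow domain maximum principle and a Faber--Krahn inequality. These results rest on bounds for $\tau$. The available sharp bounds use either rearrangements, which need a radially decreasing kernel, or barriers, which need a regular boundary. Our aim is a sharp bound that needs neither.

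\begin{theorem}\label{T1.1}
Let $L$ be any operator of the form \eqref{Opt} and $D$ any Borel set. Then for all $x\in\Rd$ and $q>0$,
\begin{equation}\label{Main}
q\,w_q(x)=1-\Exp_x[e^{-q\tau}]\le\exp\Bigl(-\int_0^\infty e^{-qt}\,\Prob_x(X_t\notin D)\,\frac{\D t}{t}\Bigr).
\end{equation}
Equality holds if $D$ is a closed half-space and $x\in\partial D$.
\end{theorem}

The equality case is the classical identity of Sparre Andersen and Spitzer \cite{Spitzer}, in its form for L\'evy processes \cite[\S45]{Sato}. Extensions of the underlying factorization to cones and semigroups are due to Greenwood and Shaked \cite{GS} and to Mogul'skii and Pecherskii \cite{MP}. We are not aware of an earlier form of \eqref{Main} for general sets. The right-hand side involves only the free semigroup applied to $\Ind_D$, and no constant is lost. Since $(t,X_t)$ is again a L\'evy process, time-dependent domains are included. The proof is combinatorial and is given in Section~\ref{S2}.

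To state the applications we use subsolutions in the semigroup sense, in the spirit of \cite[Lemma~2.2]{BM}. By Dynkin's formula the notion includes classical subsolutions.

\begin{definition}\label{D1}
Let $D$ be open and $f$ bounded and Borel. For an upper semicontinuous $u:\Rd\to\mathbb R$ we write $Lu\ge-f$ in $D$ if
\[
u(x)\le\Exp_x\Bigl[u(X_\sigma)+\int_0^\sigma f(X_t)\,\D t\Bigr],\qquad\sigma=T\wedge\tau_U,
\]
for all $T>0$, all open $U\Subset D$ and all $x\in U$.
\end{definition}

For $D$ open and $x\in D$ let
\[
h_D(x)=\int_0^\infty\bigl(e^{-t}-P_t\Ind_D(x)\bigr)\frac{\D t}{t}\in[-\infty,\infty),\qquad\Lambda_D=\exp\Bigl(\inf_Dh_D\Bigr).
\]
By Frullani's formula, $h_D$ is the natural meaning of $\log(-L)\Ind_D$.

\begin{theorem}[Logarithmic maximum principle]\label{T1.2}
For any $L$ and any open set $D$ we have $w_0\le e^{-h_D}$ in $D$. If $\Lambda_D>0$, the following also hold.
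\begin{itemize}
\item[(i)] If $u$ is bounded above, $Lu\ge-f$ in $D$ and $u\le0$ in $D^c$, then $u\le\|f^+\|_\infty\,e^{-h_D}$ in $D$.
\item[(ii)] If $u\in C_b(\Rd)$, $Lu\ge-cu$ in $D$ and $u\le0$ in $D^c$, where $c$ is bounded and Borel with $\sup c<\Lambda_D$, then $u\le0$.
\item[(iii)] $\liminf_{t\to\infty}-\frac1t\log\sup_{x\in D}\Prob_x(\tau>t)\ge\Lambda_D$.
\end{itemize}
\end{theorem}

In the setting of \cite[Lemma~3.5]{BM} the decay rate in (iii) is the principal eigenvalue. For the operators of \cite{BM} one has $P_t\Ind_D\le1\wedge|D|(4\pi t)^{-d/2}$, so $\Lambda_D\ge4\pi e^{-\gamma-2/d}|D|^{-2/d}$, where $\gamma$ is Euler's constant. Thus (ii) contains a narrow domain principle that involves neither the sector condition nor $\operatorname{diam}D$. For the fractional Laplacian in smooth bounded domains, Jarohs, Salda\~na and Weth \cite{JSW} bounded the norm of the Green operator by means of the logarithmic Laplacian. Theorem~\ref{T1.2} is a pointwise bound of this kind for all operators and all open sets.

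Because \eqref{Main} loses no constant in the exponential, it yields sharp exponents.

\begin{theorem}[Phragm\'en--Lindel\"of principle]\label{T1.3}
Suppose that $|\Psi(\xi)|\le C|\xi|^\alpha$ for $|\xi|\le1$, where $\alpha\in(0,2]$. Let $D$ be open, $x\in D$, and
\[
\rho(x)=\limsup_{T\to\infty}\frac1{\log T}\int_1^T\Prob_x(X_t\notin D)\,\frac{\D t}{t}.
\]
If $Lu\ge0$ in $D$, $u\le0$ in $D^c$ and $u(y)\le C(1+|y|)^\beta$ with $0<\beta<\alpha\rho(x)$, then $u(x)\le0$.
\end{theorem}

Let $\mathcal C$ be an open cone with vertex $0$, and let $S(\mathcal C)$ be the fraction of the unit sphere that it covers. We say that $\mathcal C$ \emph{admits the exponent} $\beta>0$ if there is a function $u$, positive somewhere, with $Lu\ge0$ in $\mathcal C$, $u\le0$ in $\mathcal C^c$ and $u(y)\le C(1+|y|)^\beta$.

\begin{corollary}[Friedland--Hayman inequality]\label{C1.1}
Let $X$ be strictly $\alpha$-stable with transition densities. If $\mathcal C$ admits the exponent $\beta$, then
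\[
\beta\ge\alpha\,\Prob_0(X_1\notin\mathcal C).
\]
For $L=-(-\Delta)^s$, and also for $L=\Delta-(-\Delta)^s$ with $\alpha=2s$, we have $\beta\ge2s\,(1-S(\mathcal C))$. In all these cases, exponents admitted by $m$ disjoint cones satisfy $\beta_1+\dots+\beta_m\ge(m-1)\alpha$.
\end{corollary}

For the Laplacian this is the bound $\beta\ge2(1-S)$ of Friedland and Hayman \cite{FH}. For the fractional Laplacian and two cones we get $\beta_1+\beta_2\ge2s$. The functions $(x_d)_\pm^s$ give equality, so the threshold in Theorem~\ref{T1.3} cannot be raised. The least value of $\beta_1+\beta_2$ governs the fractional Alt--Caffarelli--Friedman formula of Terracini, Verzini and Zilio \cite{TVZ}, and it is left undetermined in \cite{TVZ,TTV}. Theorems~\ref{T1.2}, \ref{T1.3} and Corollary~\ref{C1.1} are proved in Section~\ref{S3}.

We next turn to the boundary. For $\omega\in[0,1]$ let $\omega_*$ denote $\omega$, $\omega\log(e/\omega)$ or $\omega^{2s}$, according as $s>\frac12$, $s=\frac12$ or $s<\frac12$.

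\begin{theorem}\label{T1.4}
Let $\Psi$ be real with $K^{-1}|\xi|^{2s}\le\Psi(\xi)\le K|\xi|^{2s}$, where $0<s<1$. Suppose that $D$ is open and
\[
D\subset\{y:(y-x_0)\cdot e\ge-|y-x_0|\,\omega(|y-x_0|)\}
\]
for a unit vector $e$ and a non-decreasing $\omega:(0,\infty)\to[0,1]$ with $I=\int_0^1\omega_*(r)\frac{\D r}{r}<\infty$. Then $w_1(x)\le C|x-x_0|^s$ in $D$, with $C=C(d,s,K,I)$. If $|D|<\infty$, the same bound holds for $w_0$, with $C$ depending also on $|D|$.
\end{theorem}

The geometric hypothesis is local, since $\omega(r)=1$ imposes no restriction. For this class of operators, in which $\nu$ may be singular and the Harnack inequality may fail, the decay of order $s$ was recently proved by Grube and Ros-Oton \cite{GR} under the stronger condition $\int_0^1\omega(r)^s\frac{\D r}{r}<\infty$. For $s>\frac12$ we need only the usual Dini condition. Their Hopf lemma and boundary Harnack principle are not addressed here.

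The right-hand side of \eqref{Main} does not see sets of measure zero. Our last result accounts for them and gives a converse bound. Set
\[
\kappa_x(t)=\Prob_x\bigl(X_r\notin D\text{ for some }r\in(t,2t]\bigr),\qquad W_x(T)=\int_0^T\kappa_x(t)\,\frac{\D t}{t}.
\]
Thus $\kappa_x(t)$ is the capacitary potential of the slab $(t,2t]\times D^c$ for $\partial_t+L$, evaluated at $(0,x)$, and $W_x$ is a Wiener integral.

\begin{theorem}[Two-sided capacitary estimate]\label{T1.5}
For any $L$, any open set $D$, $x\in\Rd$ and $T>0$,
\[
\Prob_x(\tau>2T)\le e^{-W_x(T)/12}.
\]
If $\kappa_x\le\frac1{100}$ on $(0,T]$, then also $\Prob_x(\tau>T)\ge e^{-15W_x(T)}$. Moreover, $\Prob_x(\tau=0)=1$ if and only if $W_x(1)=\infty$.
\end{theorem}

Wiener criteria and moduli of continuity for kernels comparable to that of the fractional Laplacian are obtained in \cite{KLL,KLW}. For a Wiener test under Green function estimates see \cite{Hansen}, and for a criterion for Markov chains in terms of Martin capacity see \cite{BPP}. The point of Theorem~\ref{T1.5} is that the estimate is two-sided and that its constants are independent of $L$, $D$ and $d$. Some smallness is needed in the lower bound: for $L=\partial_1$, $D=\{y_1\ne1\}$ and $x=0$ we have $W_0\le\log2$, but $\tau=1$. Theorems~\ref{T1.4} and \ref{T1.5} are proved in Section~\ref{S4}.

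\section{The exit time inequality}\label{S2}

We first prove a lemma on permutations (Lemma~\ref{L2.1}), then deduce the inequality for random walks (Theorem~\ref{T2.1}), and finally pass to continuous time.

Let $\mathcal A$ be any family of non-empty subsets of $\{1,\dots,n\}$. We regard a permutation $\pi$ as a word $\pi_1\cdots\pi_n$ and set
\[
N(\pi)=\#\{k\ge1:\{\pi_1,\dots,\pi_k\}\in\mathcal A\}.
\]
Call a position $i\in\{0,\dots,n\}$ \emph{safe} if $\{\pi_{i+1},\dots,\pi_j\}\notin\mathcal A$ whenever $i<j\le n$. The position $n$ is always safe. Let $F(\pi)$ be the smallest safe position.

\begin{lemma}\label{L2.1}
There is a bijection $\Theta$ of the set of permutations such that $N(\Theta\pi)\le F(\pi)$ for all $\pi$.
\end{lemma}

The map $\Theta$ is the rearrangement used in combinatorial proofs of Sparre Andersen's equivalence principle. It goes back to Richards; see \cite{Baxter,Bertoin}. There $\mathcal A$ is defined by the sign of a sum. Our observation is that for an arbitrary family the map is still a bijection and still gives an inequality.

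\begin{proof}
Delete the letters of $\pi$ one at a time by the following rule. If the set of remaining letters belongs to $\mathcal A$, delete the leftmost remaining letter. Otherwise delete the rightmost one. Let $\pi'=\Theta\pi$ list the letters in the reverse order of their deletion.

When $k$ letters remain, they form the set $\{\pi'_1,\dots,\pi'_k\}$. Hence $N(\pi')$ is the number of deletions made by the first alternative. It also follows that $\pi$ can be recovered from $\pi'$. Starting from the empty word, for $k=1,\dots,n$ attach $\pi'_k$ on the left if $\{\pi'_1,\dots,\pi'_k\}\in\mathcal A$, and on the right otherwise. So $\Theta$ is injective, and therefore bijective.

After $i$ deletions by the first alternative, the remaining word has the form $\pi_{i+1}\cdots\pi_j$. If $i$ is safe, the first alternative never applies again. Since $i$ increases in unit steps from $0$, it cannot exceed $F(\pi)$.
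\end{proof}

\begin{theorem}\label{T2.1}
Let $S_k=\xi_1+\dots+\xi_k$ be any random walk in $\Rd$, let $A_1,A_2,\dots$ be Borel sets, and let $\sigma=\inf\{k\ge1:S_k\in A_k\}$. Then for $0<z<1$,
\begin{equation}\label{E2.1}
1-\Exp[z^\sigma]\le\exp\Bigl(-\sum_{k\ge1}\frac{z^k}{k}\,\Prob(S_k\in A_k)\Bigr).
\end{equation}
\end{theorem}

\begin{proof}
Write $p_k=\Prob(S_k\in A_k)$. Fix $n$ and apply Lemma~\ref{L2.1} to the random family
\[
\mathcal A=\Bigl\{J\subset\{1,\dots,n\}:\ J\neq\emptyset,\ \sum_{i\in J}\xi_i\in A_{|J|}\Bigr\}.
\]
For every realization, $\sum_\pi N(\pi)\le\sum_\pi F(\pi)$. The increments are exchangeable, so the laws of $N(\pi)$ and $F(\pi)$ do not depend on $\pi$. Taking expectations gives
\begin{equation}\label{E2.2}
\sum_{k=1}^np_k=\Exp[N(\mathrm{id})]\le\Exp[F(\mathrm{id})].
\end{equation}

Now restart the walk each time it meets the sets. That is, let $T_0=0$ and
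\[
T_{m+1}=\inf\{j>T_m:S_j-S_{T_m}\in A_{j-T_m}\}.
\]
This is a possibly terminating renewal process whose gaps have the law of $\sigma$. Let $\ell_n$ be the last renewal time in $\{0,\dots,n\}$. As $(\ell_n,n]$ contains no renewal, the position $\ell_n$ is safe for the identity permutation. Thus $F(\mathrm{id})\le\ell_n$. With $r_k$ the probability of a renewal at time $k$, \eqref{E2.2} yields
\begin{equation}\label{E2.3}
\sum_{k=1}^np_k\le\Exp[\ell_n]=\sum_{k=0}^nk\,r_k\,\Prob(\sigma>n-k).
\end{equation}

Put $\varphi(z)=\Exp[z^\sigma]$. Then
\[
\sum_{k\ge0}r_kz^k=\frac1{1-\varphi(z)},\qquad\sum_{j\ge0}\Prob(\sigma>j)z^j=\frac{1-\varphi(z)}{1-z}.
\]
Multiplying \eqref{E2.3} by $z^n$ and summing over $n$, we find
\[
\frac1{1-z}\sum_{k\ge1}p_kz^k\le\frac{z\varphi'(z)}{(1-\varphi(z))^2}\cdot\frac{1-\varphi(z)}{1-z}.
\]
Hence $\sum_kp_kz^{k-1}\le-\frac{\D}{\D z}\log(1-\varphi(z))$. Since $\varphi(0)=0$, integration gives \eqref{E2.1}.
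\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Let $g(t)=e^{-qt}\Prob_x(X_t\notin D)$ and $M=-\log(1-\Exp_x[e^{-q\tau}])\in[0,\infty]$. For $h>0$ apply Theorem~\ref{T2.1} with $S_k=X_{kh}-x$, $A_k=D^c-x$ and $z=e^{-qh}$. Since $\tau\le h\sigma$, we obtain
\[
M\ge\sum_{k\ge1}\frac{g(kh)}{k}\qquad\text{for every }h>0.
\]
The function $g$ is only Borel, so we average in $h$. Integrating over $[\varepsilon,2\varepsilon]$ against $\D h/h$ gives
\[
M\log2\ge\int_0^\infty g(t)\Bigl(\sum_{t/(2\varepsilon)\le k\le t/\varepsilon}\frac1k\Bigr)\frac{\D t}{t}.
\]
For each $t$ the inner sum tends to $\log2$ as $\varepsilon\to0$. Fatou's lemma now gives \eqref{Main}.

Next let $D=\{y:(y-x)\cdot e\le0\}$. Put $Y_t=(X_t-x)\cdot e$ and $\overline Y_t=\sup_{r\le t}Y_r$, and let $\mathbf e$ be an independent exponential time of rate $q$. The Wiener--Hopf factorization \cite[\S45]{Sato} states that, for $\lambda>0$,
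\[
\Exp\bigl[e^{-\lambda\overline Y_{\mathbf e}}\bigr]=\exp\Bigl(-\int_0^\infty e^{-qt}\,\Exp\bigl[1-e^{-\lambda Y_t};\,Y_t>0\bigr]\frac{\D t}{t}\Bigr).
\]
As $\lambda\to\infty$ the left-hand side tends to $\Prob_x(\tau>\mathbf e)=qw_q(x)$, and equality in \eqref{Main} follows.
\end{proof}

Since $\int_0^{1/q}(1-e^{-qt})\frac{\D t}{t}\le1$, inequality \eqref{Main} implies
\begin{equation}\label{E2.4}
q\,w_q(x)\le e\,\exp\Bigl(-\int_0^{1/q}\Prob_x(X_t\notin D)\,\frac{\D t}{t}\Bigr).
\end{equation}

\section{Maximum principles and the principal eigenvalue}\label{S3}

Here we derive Theorems~\ref{T1.2} and \ref{T1.3} and Corollary~\ref{C1.1}. We begin with a standard fact that lets us reach the boundary of an arbitrary open set.

\begin{lemma}\label{L3.1}
Let $U_m\Subset D$ be open sets increasing to $D$, let $x\in D$, and put $\sigma_m=T\wedge\tau_{U_m}$. If $v\ge0$ is bounded, upper semicontinuous and zero in $D^c$, then
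\[
\limsup_{m\to\infty}\Exp_x[v(X_{\sigma_m})]\le\|v\|_\infty\,\Prob_x(\tau>T).
\]
\end{lemma}

\begin{proof}
The times $\sigma_m$ increase to some $\sigma\le T\wedge\tau$, and $X_{\sigma_m}\to X_\sigma$ almost surely by quasi-left-continuity. If $\sigma<T$, then $X_{\sigma_m}\notin U_m$ for all $m$, so $X_\sigma\notin D$. Hence $\sigma=T\wedge\tau$. Since $D^c$ is closed, $v(X_\sigma)=0$ on $\{\tau\le T\}$. The claim follows from upper semicontinuity and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
We have $-\log q=\int_0^\infty(e^{-qt}-e^{-t})\frac{\D t}{t}$. Thus \eqref{Main} reads
\[
\log w_q(x)\le\int_0^\infty\bigl(e^{-qt}P_t\Ind_D(x)-e^{-t}\bigr)\frac{\D t}{t}\le-h_D(x).
\]
Letting $q\to0$ gives $w_0\le e^{-h_D}$. Assume now that $\Lambda_D>0$, so that $\Exp_x[\tau]\le\Lambda_D^{-1}$ in $D$.

(i) Definition~\ref{D1} and Lemma~\ref{L3.1} with $v=u^+$ give
\[
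u(x)\le\|u^+\|_\infty\Prob_x(\tau>T)+\|f^+\|_\infty w_0(x).
\]
Let $T\to\infty$.

(ii) Suppose that $D'=D\cap\{u>0\}$ is non-empty. It is open, $h_{D'}\ge h_D$ on it, and $u\le0$ outside it. Applying (i) in $D'$ with $f=cu\Ind_{D'}$ gives $\sup u\le\Lambda_D^{-1}\sup c^+\,\sup u$. This is impossible, as $\sup c^+<\Lambda_D$.

(iii) The Markov property gives $\Exp_x[\tau^k]\le k!\,\Lambda_D^{-k}$. Hence $\Exp_x[e^{\lambda\tau}]\le(1-\lambda/\Lambda_D)^{-1}$ for $0<\lambda<\Lambda_D$, and (iii) follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
Note that $\beta<\alpha\le2$. Let $R\ge1+|x|$, $T=R^\alpha$, and
\[
\phi(y)=\int_{|\xi|\le1/R}\frac{1-\cos(\xi\cdot(y-x))}{|\xi|^{d+\beta}}\,\D\xi.
\]
Constants below do not depend on $R$. The same integral over $\Rd$ is a positive multiple of $|y-x|^\beta$, and the part over $|\xi|>1/R$ is at most $CR^\beta$. Hence $u^+\le C_1(\phi+R^\beta)$, and so
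\[
u\le C_1\phi+v,\qquad v=\min\{u^+,C_1R^\beta\}.
\]

For a bounded stopping time $\sigma$, Dynkin's formula gives
\[
\Exp_x\bigl[1-e^{i\xi\cdot(X_\sigma-x)}\bigr]=\Psi(\xi)\,\Exp_x\Bigl[\int_0^\sigma e^{i\xi\cdot(X_t-x)}\,\D t\Bigr].
\]
Taking real parts and integrating in $\xi$, we get $\Exp_x[\phi(X_\sigma)]\le CR^{\beta-\alpha}\Exp_x[\sigma]$. Use this with $\sigma=\sigma_m$, and apply Lemma~\ref{L3.1} to $v$. Then
\[
u(x)\le CR^{\beta-\alpha}\Exp_x[T\wedge\tau]+C_1R^\beta\,\Prob_x(\tau>T)\le CT^{\beta/\alpha-1}\,\Exp_x[T\wedge\tau].
\]
Since $\Exp_x[T\wedge\tau]\le e\,w_{1/T}(x)$, inequality \eqref{E2.4} yields
\[
u(x)\le CT^{\beta/\alpha}\exp\Bigl(-\int_1^T\Prob_x(X_t\notin D)\,\frac{\D t}{t}\Bigr).
\]
As $\beta/\alpha<\rho(x)$, the right-hand side tends to $0$ along a sequence $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1.1}]
In the stable case $\Psi$ is homogeneous of degree $\alpha$. By scaling and the continuity of translations in $L^1$,
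\[
\Prob_x(X_t\notin\mathcal C)=\Prob_0(X_1+t^{-1/\alpha}x\notin\mathcal C)\longrightarrow\Prob_0(X_1\notin\mathcal C)\quad\text{as }t\to\infty.
\]
Now apply Theorem~\ref{T1.3} at a point where $u>0$.

For $L=\Delta-(-\Delta)^s$ we have $|\Psi(\xi)|\le2|\xi|^{2s}$ when $|\xi|\le1$. Because of the Brownian component, the laws of $X_t$ under $\Prob_x$ and $\Prob_0$ differ by at most $C|x|t^{-1/2}$ in total variation. For this operator and for $-(-\Delta)^s$, isotropy gives $\Prob_0(X_t\in\mathcal C)=S(\mathcal C)$. So $\rho=1-S(\mathcal C)$ in both cases.

Finally, the probabilities of $m$ disjoint cones add up to at most $1$, which gives the last assertion.
\end{proof}

\section{Boundary estimates}\label{S4}

This section contains the proofs of Theorems~\ref{T1.4} and \ref{T1.5}. The first is a direct application of \eqref{E2.4}.

\begin{proof}[Proof of Theorem~\ref{T1.4}]
Take $x_0=0$. As $w_1\le1$, we may assume that $\delta=|x|\in(0,1)$. Let $\delta\le r\le1$, $t=r^{2s}$ and $Z=X_t-x$. Write $Z=Z_1+Z_2$, where $Z_1,Z_2$ are the independent increments over the two halves of $[0,t]$.

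The lower bound for $\Psi$ and Fourier inversion show that $Z_i\cdot e$ and $Z\cdot e$ have densities bounded by $C/r$. Averaging $\Exp[1-\cos(\xi\cdot Z_i)]\le t\Psi(\xi)$ over $|\xi|\le1/R$ shows that $\Prob(|Z_i|>R)\le C(r/R)^{2s}$. If $|Z|>2^{j-1}r$, then one of the $|Z_i|$ exceeds $2^{j-2}r$. Conditioning on that increment, we obtain for $j\ge1$ and $\varepsilon>0$
\begin{equation}\label{E4.1}
\Prob_x\bigl(|Z|>2^{j-1}r,\ |Z\cdot e|\le\varepsilon r\bigr)\le C2^{-2sj}\min\{1,\varepsilon\}.
\end{equation}

By symmetry $\Prob_x(Z\cdot e>0)=\frac12$. If $x+Z\in D$, $Z\cdot e\le0$ and $|Z|\le2^jr$ with $j\ge0$, the hypothesis on $D$ gives
\[
|Z\cdot e|\le\delta+2^{j+1}r\,\omega(2^{j+1}r).
\]
We decompose according to the dyadic size of $|Z|$, using the density bound for $j=0$ and \eqref{E4.1} for $j\ge1$. This gives
\[
\Prob_x(X_t\notin D)\ge\frac12-C\frac\delta r-C\sum_{j\ge1}2^{-2sj}\min\{1,2^j\omega(2^jr)\}.
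\]

Now $\sum_j2^{-2sj}\min\{1,2^j\omega\}\le C\omega_*$ for $\omega\in[0,1]$. Therefore
\[
\int_0^1\sum_{j\ge1}2^{-2sj}\min\{1,2^j\omega(2^jr)\}\frac{\D r}{r}
\le\sum_{j\ge1}2^{-2sj}\Bigl(j+\int_0^1\min\{1,2^j\omega(r)\}\frac{\D r}{r}\Bigr)\le C(1+I).
\]
Since $\D t/t=2s\,\D r/r$, it follows that
\[
\int_{\delta^{2s}}^1\Prob_x(X_t\notin D)\,\frac{\D t}{t}\ge s\log\frac1\delta-C(1+I).
\]
By \eqref{E2.4} with $q=1$ we conclude that $w_1(x)\le C\delta^s$.

If $|D|<\infty$, then $P_t\Ind_D\le C|D|t^{-d/(2s)}$, so $w_0$ is bounded by Theorem~\ref{T1.2}. The identity $w_0(x)=w_1(x)+\Exp_x[\int_0^\tau e^{-t}w_0(X_t)\,\D t]$ then gives $w_0\le(1+\|w_0\|_\infty)\,w_1$.
\end{proof}

Theorem~\ref{T1.5} depends on the decorrelation of dyadic times. The next lemma is a special case of the maximal correlation theorem of Dembo, Kagan and Shepp \cite{DKS}. Let $(\mathcal F_t)$ be the completed natural filtration of $X$.

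\begin{lemma}\label{L4.1}
For bounded Borel $g$ and $t>0$ we have $\Var\bigl(\Exp_x[g(X_{2t})\,|\,\mathcal F_t]\bigr)\le\frac12\Var\bigl(g(X_{2t})\bigr)$.
\end{lemma}

\begin{proof}
We may assume that $G=g(X_{2t})$ has mean zero. Write $X_{2t}=x+Y+Y'$, where the increments $Y,Y'$ are independent and have the same law. Then $\Exp[G\,|\,\mathcal F_t]=h(Y)$ and $\Exp[G\,|\,Y']=h(Y')$ with the same function $h$. Hence
\[
2\|h(Y)\|_2^2=\Exp\bigl[G\,(h(Y)+h(Y'))\bigr]\le\sqrt2\,\|G\|_2\,\|h(Y)\|_2.\qedhere
\]
\end{proof}

The following lemma is modelled on the hitting estimates for random walks on expanders \cite{AKS,AFWZ}.

\begin{lemma}\label{L4.2}
Let $t_k=2^kt_0$. For $0\le k<n$ let $E_k$ be an event determined by the path of $X$ on $[t_k,t_{k+1}]$. Put $\pi_k=\Prob_x(E_k)$ and $\Pi=\sum_k\pi_k$. Then the probability that none of the $E_k$ occurs is at most $e^{-\Pi/16}$. If $\pi_k\le\frac1{100}$ for all $k$, it is at least $e^{-10\Pi}$.
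\end{lemma}

\begin{proof}
Let $u_n=1$ and $u_k=\Exp_x[\Ind_{E_k^c}u_{k+1}\,|\,\mathcal F_{t_k}]$. By the Markov property $u_k$ is a function of $X_{t_k}$, with values in $[0,1]$. Write $m_k=\Exp_x[u_k]$, $v_k=\Var(u_k)$ and $Q_k=m_k^2+v_k$. The probability in question is $m_0$.

Since $0\le u_k\le\Exp_x[u_{k+1}\,|\,\mathcal F_{t_k}]$, Lemma~\ref{L4.1} gives
\begin{equation}\label{E4.2}
Q_k\le m_{k+1}^2+\tfrac12v_{k+1}=Q_{k+1}-\tfrac12v_{k+1}.
\end{equation}
Jensen's inequality and $u_{k+1}^2\ge\frac12m_{k+1}^2-(u_{k+1}-m_{k+1})^2$ give
\begin{equation}\label{E4.3}
Q_k\le Q_{k+1}-\Exp_x[\Ind_{E_k}u_{k+1}^2]\le Q_{k+1}-\tfrac12\pi_km_{k+1}^2+v_{k+1}.
\end{equation}
Adding $\frac34$ of \eqref{E4.2} to $\frac14$ of \eqref{E4.3}, we obtain $Q_k\le(1-\pi_k/8)\,Q_{k+1}$. Hence $m_0\le Q_0^{1/2}\le e^{-\Pi/16}$.

Now suppose that $\pi_k\le\frac1{100}$ for all $k$. Put $\theta_k=v_k/m_k^2$ and $\delta_k=1-m_k/m_{k+1}\ge0$. We show by backward induction that $m_k>0$ and $\theta_k\le1$; note that $m_n=1$ and $\theta_n=0$. Assume this for $k+1$. Since $m_{k+1}-m_k=\Exp_x[\Ind_{E_k}u_{k+1}]$, the Cauchy--Schwarz inequality gives
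\begin{equation}\label{E4.4}
\delta_k\le\pi_k+\sqrt{\pi_k\theta_{k+1}}\le0.11.
\end{equation}
In particular $m_k>0$. By \eqref{E4.2}, $1+\theta_k\le(1+\frac12\theta_{k+1})(1-\delta_k)^{-2}$. Since $(1-\delta)^{-2}\le1+2.4\,\delta$ on $[0,0.11]$, we get
\[
\theta_k\le\tfrac12\theta_{k+1}+3.6\,\delta_k\le1,
\]
which completes the induction.

Summing the last inequality gives $\sum\theta_k\le7.2\sum\delta_k$. By \eqref{E4.4}, $\delta_k\le5\pi_k+\theta_{k+1}/16$. Therefore $\sum\delta_k\le5\Pi+0.45\sum\delta_k$, and so $\sum\delta_k\le9.1\,\Pi$. Finally,
\[
m_0=\prod_k(1-\delta_k)\ge\exp\Bigl(-1.06\sum_k\delta_k\Bigr)\ge e^{-10\Pi}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.5}]
For $t\in(T/2,T]$ let $\Pi(t)=\sum_{k\ge0}\kappa_x(2^{-k}t)$, and let $H(t)$ be the probability that $X$ stays in $D$ throughout $(0,2t]$. Then
\[
\Prob_x(\tau>2T)\le H(t)\le\Prob_x(\tau>T).
\]
Apply Lemma~\ref{L4.2} to the events of visiting $D^c$ during $(2^{-k}t,2^{1-k}t]$, $0\le k<n$, and let $n\to\infty$. This gives $H(t)\le e^{-\Pi(t)/16}$. It also gives $H(t)\ge e^{-10\Pi(t)}$ when $\kappa_x\le\frac1{100}$ on $(0,T]$.

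The mean of $\Pi$ over $(T/2,T]$ with respect to $\D t/t$ is $W_x(T)/\log2$. Since $16\log2<12$ and $10/\log2<15$, both estimates follow by choosing $t$ suitably.

If $W_x(1)=\infty$, then $W_x(T)=\infty$ for all $T>0$, and the upper estimate gives $\tau=0$ almost surely. If $W_x(1)<\infty$, then $W_x(T)\to0$ as $T\to0$. The union bound $H(t)\ge1-\Pi(t)$ then gives $\Prob_x(\tau>T)\ge1-W_x(T)/\log2>0$ for small $T$.
\end{proof}

\end{document}
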